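\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fb}{\mathfrak b}
\newcommand{\Fd}{\mathfrak d}
\newcommand{\Ff}{\mathfrak f}
\newcommand{\Fq}{\mathfrak q}
\newcommand{\RG}{\mathrm G}
\newcommand{\RP}{\mathrm P}
\newcommand{\RU}{\mathrm U}
\newcommand{\Nm}{\mathrm N}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
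\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\begin{document}

\title[A converse theorem without functional equations]{A Converse Theorem for $\GL_n$ without Functional Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Euler product of degree~$n$ over a number field comes from a cuspidal automorphic representation of~$\GL_n$ as soon as its twists by cusp forms of rank at most~$n$ are entire and satisfy the convexity bound. In rank~$n$, only twists which are sufficiently ramified at one place are needed. No functional equation is assumed, and no gamma factor, root number, ramified Euler factor or central character is given. We also show that no Euler product has all its automorphic twists entire and of polynomial growth in the conductor.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The converse problem asks how much one must know about the twists of a representation of~$\GL_n$ in order to recognize it. Over a $p$-adic field, Jacquet conjectured that a generic representation is determined by the gamma factors of its twists of rank at most~$[\frac n2]$. This was proved for prime~$n$ in~\cite{ALSX16}, and in general in~\cite{C19,JL18}. Over a number field, the problem is to decide whether a given Euler product is automorphic. The theorems of Weil~\cite{W67}, of Jacquet and Langlands~\cite{JL70}, of Jacquet, Piatetski-Shapiro and Shalika~\cite{JPSS79}, and of Cogdell and Piatetski-Shapiro~\cite{CPS94,CPS99} say that it is, provided that enough twisted $L$-functions are entire, are bounded in strips, and satisfy prescribed functional equations.

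In all of these global theorems it is the functional equation which produces automorphy, since it encodes invariance under a Weyl element. Even to state it, one needs local factors at every place, and supplying these is a large part of the work in applications (see~\cite{CKPSS04}). Here we show that the functional equation can be omitted altogether: it is a consequence of analytic continuation and growth.

Let~$F$ be a number field, let~$\RG_r=\GL_r$, and fix~$n\ge1$ and a finite set~$S$ of finite places of~$F$. Our only datum is a family~$A=(A_v)$ of semisimple conjugacy classes in~$\GL_n(\BC)$, indexed by the finite places~$v\notin S$, whose eigenvalues satisfy
\[
q_v^{-\theta}\le|\alpha_{v,i}|\le q_v^{\theta}
\]
for some~$\theta\ge0$. If~$\tau$ is a unitary cuspidal automorphic representation of~$\RG_r(\BA)$, we call~$r$ its \emph{rank} and write~$L(s,\tau_v)=\prod_{j=1}^r(1-\beta_{v,j}q_v^{-s})^{-1}$, where some~$\beta_{v,j}$ may be zero. For~$\re s$ large, we put
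\[
L(s,A\times\tau)=\prod_{v\notin S}\ \prod_{i,j}\left(1-\alpha_{v,i}\beta_{v,j}q_v^{-s}\right)^{-1},
\]
the product being over finite places. We denote by~$C(\tau)$ the analytic conductor of~$\tau$.

Let~$\CT$ be a set of such~$\tau$, stable under twisting by~$|\det|^{it}$ for~$t\in\BR$, and let~$d>0$. We say that~$A$ \emph{satisfies hypothesis~$\CG_d$ on~$\CT$} if
\begin{itemize}
\item[($\CG_d$)\ ] $L(s,A\times\tau)$ is entire for all~$\tau\in\CT$, and there is~$B\ge0$ such that, for every~$T>0$,
\[
L(\sigma,A\times\tau)\ll_T C(\tau)^{dT+B}\qquad(\tau\in\CT,\ \sigma\in\BR,\ \sigma\ge-T).
\]
\end{itemize}
Since~$\CT$ is stable under twisting, this also bounds~$L(s,A\times\tau)$ for non-real~$s$. For~$d=n$ it is a weak form of the convexity bound. Given~$v_0\in S$ and an integer~$M$, let~$\CT(v_0,M)$ consist of all~$\tau$ of rank less than~$n$, together with those of rank~$n$ whose conductor has exponent at least~$M$ at~$v_0$. Our main result is:

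\begin{thm}\label{thm:main}
Let~$v_0\in S$. The following are equivalent:
\begin{enumerate}
\item there is a cuspidal automorphic representation~$\pi$ of~$\RG_n(\BA)$ such that, for every finite~$v\notin S$, the representation~$\pi_v$ is unramified with Satake parameter~$A_v$;
\item for some~$M$ and some~$d<n+\frac12$, the family~$A$ satisfies hypothesis~$\CG_d$ on~$\CT(v_0,M)$.
\end{enumerate}
\end{thm}

Deleting an Euler factor preserves~$\CG_d$, so it is harmless to assume that~$S$ is non-empty. Some twists of rank~$n$ have to be left out, because~$L(s,\pi\times\widetilde\pi)$ has a pole.

Under~(2), then, there exist gamma factors, root numbers and Euler factors at~$S$ for which all the twisted $L$-functions satisfy the standard functional equations, and~$v\mapsto\det A_v$ is a Hecke character. None of this is assumed. The theorem applies, for instance, to the Frobenius classes of a motive, or to the image of the Satake parameters of an automorphic representation under a representation of the $L$-group. In the second case it is a criterion for the existence of a cuspidal functorial lift which involves only partial $L$-functions, and so needs no theory of local gamma factors.

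For larger~$d$ we prove the following.

\begin{thm}\label{thm:growth}
Let~$d\ge n$. No family~$A$ satisfies hypothesis~$\CG_d$ on the set of all~$\tau$ of rank at most~$d$.
\end{thm}

Thus polynomial growth of any exponent forces some twist to have a singularity. For families like those expected from tempered cusp forms, this identifies~$A$ up to a small error.

\begin{cor}\label{cor:growth}
Suppose that all~$|\alpha_{v,i}|=1$ and that~$\sum_v|\tr A_v|^2q_v^{-\sigma}\le\log\frac1{\sigma-1}+O(1)$ as~$\sigma\to1^+$. Let~$d\ge n$. Suppose that, for all~$\tau$ of rank at most~$d$, the function~$L(s,A\times\tau)$ is meromorphic on~$\BC$ with no pole off the line~$\re s=1$, and that~$\CG_d$ holds on the set of those~$\tau$ for which it is entire. Then there is a unitary cuspidal representation~$\pi$, with Satake parameters~$A(\pi_v)$, such that
\[
\sum_v\frac{|\tr A_v-\tr A(\pi_v)|^2}{q_v}<\infty .
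\]
\end{cor}

The analytic hypotheses in the converse theorem have been weakened before, mostly for~$\GL_2$. Poles are allowed in~\cite{B03,BK11}, and unspecified root numbers in~\cite{B19,AK26}. In~\cite{BBB18,BLZ26} the Euler product is used as a substitute for twists; our use of identities between imprimitive twists is in the same spirit. Venkatesh~\cite{V02}, and Blomer and Leung~\cite{BL24}, reprove converse theorems for~$\GL_2$ and~$\GL_3$ by finding a pole in a twist of full rank, which is the closest precedent for Theorem~\ref{thm:growth}. All of these works assume a functional equation, and we know of no earlier converse theorem for~$\GL_n$ which does not.

There is a price. We use twists of rank~$n$, where~\cite{CPS99} stops at~$n-2$; we need bounds which are uniform in the twist; and Theorem~\ref{thm:main} detects only cuspidal representations. We do not deduce any new case of functoriality here, and we do not know whether Theorem~\ref{thm:main} holds for large~$d$ if more twists are allowed.

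We end with an outline of the proof. From~$A$ we build, as in~\cite{CPS94}, a Poincar\'e series~$\Theta(y,g)$ on the mirabolic subgroup of~$\RG_{n+1}$; here~$y\in\BA^n$ and~$g\in\RG_n(\BA)$. For~$n=1$ it is an additively twisted sum of the Dirichlet coefficients, of length~$X=|\det g|^{-1}$. Sections~\ref{S:whittaker} and~\ref{S:poincare} give its basic properties. As a function of~$g$, it involves only representations whose conductor is at most about the height of~$y$. So hypothesis~$\CG_d$ makes it very small when this height is below~$X^{1/d}$ and~$y$ has a large denominator at~$v_0$ (Section~\ref{S:twist}).

On the other hand,~$y$ can always be moved to a point of height about~$X^{1/(n+1)}$, as in Dirichlet's approximation theorem. Since~$d<n+1$, there is room to prescribe the denominator at~$v_0$ as well. We deduce in Section~\ref{S:heights} that~$\Theta$ is very small whenever~$y$ has small height and a denominator outside~$S$. Such terms are exactly the obstruction to~$\Theta$ being a Hecke eigenfunction. Hence a suitable limit of~$\Theta$ is a cuspidal eigenfunction with the required eigenvalues (Section~\ref{S:converse}). Theorem~\ref{thm:growth} is proved in Section~\ref{S:growth}.

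\subsection{Notation}

We write~$\BA$ for the ring of ad\`eles of~$F$ and~$|\cdot|_v$ for the normalized absolute value at~$v$. For~$v$ finite,~$\Fo_v$ is the ring of integers,~$\varpi_v$ is a uniformizer and~$q_v$ is the order of the residue field. We fix a non-trivial character~$\psi$ of~$F\bs\BA$.

Let~$\RU_r\subset\RG_r$ be the upper unitriangular subgroup, with character~$\psi_r(u)=\psi(\sum u_{i,i+1})$. Let~$e_r$ be the row vector~$(0,\ldots,0,1)$, let~$\RP_r$ be its stabilizer, and put~$[\RG_r]=\RG_r(F)\bs\RG_r(\BA)$. For a vector~$x$ over~$F_v$ we put~$\|x\|_v=\max|x_i|_v$. The \emph{height} of a column vector~$y\in\BA^r$ is
\[
H(y)=\prod_v\max(1,\|y_v\|_v).
\]

The infinitesimal character of~$\tau_\infty$ is a family~$\mu=(\mu_{\iota,j})$, indexed by the embeddings~$\iota:F\to\BC$ and~$1\le j\le r$. We take
\[
C(\tau)=\Nm\Ff(\tau)\,C_\infty(\mu),\qquad C_\infty(\mu)=\prod_{\iota,j}(1+|\mu_{\iota,j}|),
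\]
where~$\Ff(\tau)$ is the conductor. This is the usual analytic conductor, up to a bounded factor.

Implied constants may depend on~$F$,~$A$, the rank, the fixed test functions and the constants in the hypotheses. Exponents written~$O(1)$ never depend on~$T$. A quantity depending on~$X\ge1$ is \emph{negligible} if it is~$O_T(X^{-T})$ for every~$T$. Since~$\CG_d$ gets weaker as~$d$ grows, we always assume that~$d\ge n$.

\section{Whittaker functions}\label{S:whittaker}

In this section, we attach local Whittaker functions on~$\RG_r$ to~$A$, for~$r\ge n$, and we bound the conductors of the representations which pair with their additive twists.

First let~$v$ be finite, and suppose that~$\psi_v$ has conductor~$\Fo_v$. We drop~$v$ from~$\Fo_v$,~$\varpi_v$ and~$q_v$. Let~$\alpha=(\alpha_1,\ldots,\alpha_r)$ consist of the eigenvalues of~$A_v$ followed by zeros; if~$v\in S$, we take~$\alpha=0$. For~$u\in\RU_r(F_v)$,~$\lambda\in\mathbb Z^r$ and~$\kappa\in\RG_r(\Fo)$, we put
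\[
W_v(u\varpi^\lambda\kappa)=\begin{cases}
\psi_r(u)\,\delta_{\mathrm B}^{1/2}(\varpi^\lambda)\,s_\lambda(\alpha)&\text{if }\lambda_1\ge\cdots\ge\lambda_r\ge0,\\
0&\text{otherwise,}
\end{cases}
\]
where~$s_\lambda$ is the Schur polynomial and~$\delta_{\mathrm B}$ is the modulus character. If no~$\alpha_i$ is zero then, by Shintani's formula~\cite{S76},
\[
W_v(g)=W_v^\circ(g)\,\mathbf 1_{\Fo^r}(e_rg),
\]
where~$W_v^\circ$ is the normalized spherical Whittaker function with Satake parameter~$\alpha$.

Let~$\tau$ be an irreducible unitary generic representation of~$\RG_r(F_v)$, with conductor exponent~$c$ and with~$L(s,\tau)=\prod_j(1-\beta_jq^{-s})^{-1}$; recall that~$|\beta_j|\le q^{1/2}$. Let~$W'$ lie in its $\psi_r^{-1}$-Whittaker model. Let~$y\in F_v^r$, and write~$\max(1,\|y\|_v)=q^k$. We put
\[
Z_b=\int W_v(g)\psi_v(e_rgy)W'(g)\,dg,\qquad
Q(x)=\prod_{i,j}(1-\alpha_i\beta_jx)\cdot\sum_{b\ge0}Z_bx^b,
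\]
where the integral is over the compact part of the support in~$\RU_r(F_v)\bs\RG_r(F_v)$ on which~$|\det g|_v=q^{-b}$.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item The series~$Q$ is a polynomial of degree at most~$n(k-c)$. In particular, it is zero if~$c>k$.
\item If~$|x|=q^T$ with~$T>0$, then~$|Q(x)|\le q^{n(k-c)T+O(k)}\sum_{b\le nk}|Z_b|$.
\item If~$\alpha=0$, then~$Q=0$ unless~$c\ge k-r$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the~$\alpha_i$ as variables. The coefficient~$Q_b$ of~$x^b$ in~$Q$ is a homogeneous polynomial of degree~$b$ in~$\alpha$, so it is determined by its values when all~$|\alpha_i|=1$. For such~$\alpha$, let~$\rho$ be the irreducible unramified principal series with parameter~$\alpha$, and put~$x=q^{-s}$. Then~$\sum Z_bx^b$ is the Rankin--Selberg integral~$\Psi(s,W_v^\circ,W',\Phi)$, with~$\Phi(\xi)=\mathbf 1_{\Fo^r}(\xi)\psi_v(\xi y)$.

By~\cite[Theorems~2.7,~3.1 and~9.5]{JPSS83}, the local factors of~$\rho\times\tau$ are the products of those of the twists of~$\tau$ by the characters inducing~$\rho$. Moreover~$Q$ is a polynomial, and
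\[
Q(x)=\frac{\Psi(s,W_v^\circ,W',\Phi)}{L(s,\rho\times\tau)}
=\pm\,\eps(s,\rho\times\tau,\psi_v)^{-1}\,
\frac{\Psi(1-s,\widetilde W_v^\circ,\widetilde W',\widehat\Phi)}{L(1-s,\widetilde\rho\times\widetilde\tau)} .
\]
Put~$z_i=(\alpha_ix)^{-1}$. The epsilon factor is a constant multiple of~$(z_1\cdots z_r)^{-c}$. The inverse of the last $L$-factor is a polynomial~$R(z)$ of degree at most~$r$ in each variable. The function~$\widetilde W_v^\circ$ is spherical with parameter~$\alpha^{-1}$, and~$\widehat\Phi$ is the characteristic function of a coset~$\pm{}^ty+\Fo^r$. So, by the Iwasawa decomposition, the last integral is a series in the~$s_\lambda(z)$ with~$\lambda_r\ge-k$, and only~$\lambda_r=-k$ occurs if~$k\ge1$. Hence
\begin{equation}\label{eqn:Q}
(z_1\cdots z_r)^{k-c}\,Q(x)=R(z)\sum_{\nu_1\ge\cdots\ge\nu_r\ge0}b_\nu s_\nu(z),
\end{equation}
where the~$b_\nu$ do not depend on~$\alpha$ or~$x$, and~$\nu_r=0$ in every term if~$k\ge1$.

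Comparing homogeneous parts in~\eqref{eqn:Q}, we see that each~$Q_b$ has degree at most~$k-c$ in each~$\alpha_i$. At most~$n$ of the actual~$\alpha_i$ are non-zero, and~(1) follows. So does~(2), because the coefficients of degree at most~$nk$ in~$\prod(1-\alpha_i\beta_jx)$ have absolute values summing to at most~$q^{O(k)}$.

For~(3), we have~$Q=Q_0$ when~$\alpha=0$. Suppose that~$k-c>r$, and multiply~\eqref{eqn:Q} by~$\Delta=\prod_{i<j}(z_i-z_j)$. As~$\nu_r=0$, each monomial of~$\Delta s_\nu=\det(z_i^{\nu_j+r-j})$ omits some variable. Thus each monomial on the right has degree at most~$r$ in some variable. But each monomial of~$Q_0\Delta\cdot(z_1\cdots z_r)^{k-c}$ has degree greater than~$r$ in every variable. Hence~$Q_0=0$.
\end{proof}

Now suppose that~$r=n$ and~$v\notin S$. If~$g_1\in\RG_n(F_v)$ has integral entries, then orthogonality of the characters of~$\Fo^n/\Fo^ng_1$ gives
\begin{multline}\label{eqn:localhecke}
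W_v^\circ(gg_1)\,\mathbf 1_{\Fo^n}(e_ng)\,\psi_v(e_ngy)\\
=|\det g_1|_v\sum_{b\in g_1^{-1}\Fo^n/\Fo^n}W_v(gg_1)\,\psi_v\bigl(e_ngg_1(g_1^{-1}y+b)\bigr).
\end{multline}

We turn to the archimedean places, where~$A$ gives us no information. We fix \emph{any} non-zero smooth function~$W_\infty$ on~$\RG_r(F_\infty)$ which satisfies~$W_\infty(ug)=\psi_r(u)W_\infty(g)$ and is compactly supported modulo~$\RU_r(F_\infty)$. The next lemma replaces Lemma~\ref{lem:local}(1). The principle behind it is that of the analytic newvectors of~\cite{JN19}.

\begin{lem}\label{lem:capelli}
For each integer~$J\ge0$ there is a finite subset~$\CD_J$ of the centre of the enveloping algebra of~$\RG_r(F_\infty)$ with the following properties.
\begin{enumerate}
\item For every infinitesimal character~$\mu$, we have~$C_\infty(\mu)^J\ll_J\sum_{D\in\CD_J}|D(\mu)|$.
\item Let~$D\in\CD_J$,~$y\in F_\infty^r$ and~$|\re s|\le T$, and put~$Y=\prod_{v\mid\infty}\max(1,\|y_v\|_v)$. Then, uniformly in~$g$,
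\[
D\bigl(W_\infty(g)\psi_\infty(e_rgy)|\det g|^s\bigr)\ll_{J,T}(1+|s|)^{O_J(1)}\,Y^J .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For each~$\iota$, let~$E^\iota_{ab}$ be the standard basis of the corresponding factor~$\mathfrak{gl}_r(\BC)$ of the complexified Lie algebra. The Capelli element
\[
D_\iota(z)=\sum_{w\in S_r}\operatorname{sgn}(w)\prod_{b=1}^r\left(E^\iota_{w(b),b}+\bigl(z+\tfrac{r+1}2-b\bigr)\delta_{w(b),b}\right),
\]
with the factors in increasing order of~$b$, is central and acts by~$\prod_j(z+\mu_{\iota,j})$ (see~\cite{HU91}). Let~$\CD_J$ consist of the products~$\prod_\iota D_\iota(z_\iota)^J$ with all~$z_\iota\in\{0,\ldots,r\}$. The Mahler measure of a polynomial of degree~$r$ is bounded by a constant times its largest absolute value at~$0,\ldots,r$. This gives~(1).

For~(2), note that~$D$ commutes with right translations. Translating by an element of the maximal compact subgroup, we may assume that only the last coordinate~$y_r$ of~$y$ is non-zero. Now~$E^\iota_{ab}$ multiplies~$\psi_\infty(e_rgy)$ by a constant times~$\iota((e_rg)_a\,y_b)$, which vanishes unless~$b=r$. Each monomial of~$D_\iota(z)$ has just one factor with~$b=r$. Therefore
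\[
D_\iota(z)\bigl(f\cdot\psi_\infty(e_rgy)\bigr)=\bigl(D'f+\iota(y_r)D''f\bigr)\,\psi_\infty(e_rgy),
\]
where the differential operators~$D',D''$ are independent of~$y$ and commute with left translation by~$\RU_r(F_\infty)$. Iterating this gives~(2).
\end{proof}

\section{Poincar\'e series}\label{S:poincare}

In this section, we define the series~$\Theta$ and record those of its properties which hold for any family~$A$.

Choose a finite id\`ele~$\Fd$ such that~$x\mapsto\psi(\Fd^{-1}x)$ has conductor~$\Fo_v$ at every finite place, and use this character to define the functions~$W_v$. Put~$a_r=\diag(\Fd^r,\ldots,\Fd^2,\Fd)$ and
\[
W(g)=W_\infty(g_\infty)\prod_{v<\infty}W_v\bigl((a_rg)_v\bigr).
\]
Then~$W(ug)=\psi_r(u)W(g)$. Moreover~$\psi(e_rgy)=\psi(\Fd^{-1}e_ra_rgy)$, so the results of Section~\ref{S:whittaker} apply in the variable~$a_rg$. For~$g\in\RG_r(\BA)$ and~$y\in\BA^r$, we put~$X(g)=|\det g|^{-1}$ and
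\[
\Theta(y,g)=\sum_{\gamma\in\RU_r(F)\bs\RG_r(F)}W(\gamma g)\,\psi(e_r\gamma gy).
\]
This is left $\RG_r(F)$-invariant in~$g$, it depends on~$y_v$ only modulo~$\Fo_v^r$ for finite~$v$, and
\begin{equation}\label{eqn:periodic}
\Theta(y+g^{-1}\xi,g)=\Theta(y,g)\qquad\text{for }\xi\in F^r.
\end{equation}

Let~$\|g\|$ be the usual norm on~$\RG_r(\BA)$, as in~\cite[I.2.2]{MW95}. We have~$\|gg'\|\ll\|g\|\|g'\|$ and~$\|g^{-1}\|=\|g\|$. The compact set~$\mathcal B(R)=\{g:\|g\|\le R\}$ has volume~$\ll R^{O(1)}$ and contains~$\ll R^{O(1)}$ rational points. For a function~$f$ on~$\RU_r(F)\bs\RG_r(\BA)$, we write~$\CP f(g)=\sum_\gamma f(\gamma g)$, with~$\gamma$ as above.

\begin{lem}\label{lem:trivial}
Let~$R\ge1$.
\begin{enumerate}
\item If~$|f|\le1$ and~$f$ is supported in the image of~$\mathcal B(R)$, then so is~$\CP f$. Its supremum and its norm in~$L^2([\RG_r])$ are~$\ll R^{O(1)}$.
\item On the set where~$X(g)\le R$, we have~$W\ll R^{O(1)}$, and~$W$ is supported in the image of~$\mathcal B(R')$, for some~$R'\ll R^{O(1)}$.
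\end{enumerate}
\end{lem}

\begin{proof}
If~$\CP f(g)\ne0$, we may assume that~$\|g\|\le R$. Then each non-zero term comes from some~$\gamma$ with~$\|\gamma\|\ll R^2$, which gives~(1). For~(2), a point of the support has the form~$u\cdot g_\infty\cdot a_r^{-1}(\varpi_v^{\lambda_v}\kappa_v)_v$, where~$u\in\RU_r(\BA)$ and~$g_\infty$ lie in fixed compact sets, the~$\lambda_v$ are partitions, and~$\prod q_v^{|\lambda_v|}\asymp X(g)$. It remains to note that~$|s_{\lambda_v}(\alpha)|\le(rq_v^\theta)^{|\lambda_v|}$.
\end{proof}

In particular the sum defining~$\Theta$ is finite, and~$\Theta(y,g)\ll(1+X(g))^{O(1)}$ uniformly in~$y$ and~$g$. By~\eqref{eqn:periodic}, the function~$u\mapsto\Theta(g^{-1}u,g)$ is defined on~$F^r\bs\BA^r$. Its Fourier coefficient at the character~$\psi(e_ru)$ is
\begin{equation}\label{eqn:V}
V(g)=\sum_{\gamma\in\RU_r(F)\bs\RP_r(F)}W(\gamma g),\qquad\text{so that}\quad|V(g)|\le\sup_y|\Theta(y,g)|.
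\end{equation}

For the rest of this section we take~$r=n$. For finite~$v\notin S$, let~$\omega_v=\det A_v$, and let~$z_v\in\RG_n(F_v)$ be the scalar matrix~$\varpi_v$. Taking~$g_1=z_v^i$ in~\eqref{eqn:localhecke}, we get
\begin{equation}\label{eqn:dilate}
\Theta(y,g)=(\omega_vq_v^n)^{-i}\sum_{b\in\varpi_v^{-i}\Fo_v^n/\Fo_v^n}\Theta(y^{(b)},gz_v^i),
\end{equation}
where~$y^{(b)}$ is obtained from~$y$ by replacing~$y_v$ by~$\varpi_v^{-i}y_v+b$.

For~$1\le j\le n$, write the double coset of~$\diag(\varpi_v1_j,1_{n-j})$ under~$\RG_n(\Fo_v)$ as~$\bigsqcup_lg_l\RG_n(\Fo_v)$. The associated Hecke operator~$T_{v,j}$ acts on~$W_v^\circ$ by~$\chi_j(A_v)=q_v^{j(n-j)/2}\tr\wedge^jA_v$. Summing~\eqref{eqn:localhecke} over the~$g_l$, we find that, if~$y_v=0$, then
\begin{equation}\label{eqn:hecke}
q_v^j\,\chi_j(A_v)\,\Theta(y,g)=\sum_l\ \sum_{b\in g_l^{-1}\Fo_v^n/\Fo_v^n}\Theta(y+b,gg_l).
\end{equation}

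We now fix a finite place~$v_1\notin S$, and abbreviate~$z=z_{v_1}$ and~$q_1=q_{v_1}$.

\begin{lem}\label{lem:lower}
There is~$g_0\in\RG_n(\BA)$ such that~$\sup_y|\Theta(y,g_0z^i)|$ is not negligible in terms of~$X(g_0z^i)\asymp q_1^{ni}$, as~$i\to\infty$.
\end{lem}

\begin{proof}
Integrating over one column of~$\RU_n$ at a time shows that~$W$ is the $\psi_n$-Fourier coefficient of~$V$. So~$V(g_0)\ne0$ for some~$g_0$. Then~$e_na_ng_0$ is integral at~$v_1$, and therefore~$V(g_0z^i)=\omega_{v_1}^iV(g_0)$ for~$i\ge0$. Now apply~\eqref{eqn:V}.
\end{proof}

\section{Twisting by cusp forms}\label{S:twist}

In this section, we translate hypothesis~$\CG_d$ into a bound for~$\Theta(y,g)$ when~$y$ has small height. The rank~$r\ge n$ is again arbitrary.

We use Langlands' spectral decomposition~\cite{MW95} in the following form. For~$\Phi\in C_c^\infty([\RG_r])$,
\[
\|\Phi\|_2^2=\int\sum_E|\langle\Phi,E\rangle|^2\,d\Pi,\qquad\langle\Phi,E\rangle=\int_{[\RG_r]}\Phi(g)E(g)\,dg .
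\]
Here~$\Pi$ runs over the representations unitarily induced from discrete automorphic representations of Levi subgroups, including~$\RG_r$ itself. The function~$E$ runs over the Eisenstein series attached to an orthonormal basis of~$\Pi$ made of pure tensors.

If~$\Phi=\CP f$, with~$f$ transforming by~$\psi_r$, then~$\langle\Phi,E\rangle$ depends only on the Whittaker coefficient~$W_E$ of~$E$. Residual representations are not generic~\cite{MW89}, so only those~$\Pi$ induced from cuspidal representations~$\tau_1,\ldots,\tau_l$ contribute. For these, each finite component~$\Pi_v$ is irreducible~\cite{Be84}, unitary and generic, so~$W_E$ is a product of local Whittaker functions. We put~$L(s,A\times\Pi)=\prod L(s,A\times\tau_i)$, and note that~$C(\Pi)=\prod C(\tau_i)$. Let~$\|\Phi\|_\CT^2$ be the contribution to~$\|\Phi\|_2^2$ of those~$\Pi$ for which all the~$\tau_i$ lie in~$\CT$.

Fix~$w\in C_c^\infty(\BR_{>0})$ and put~$\Theta_{y,X}(g)=\Theta(y,g)\,w(X|\det g|)$. By Lemma~\ref{lem:trivial}, this lies in~$C_c^\infty([\RG_r])$.

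\begin{prop}\label{prop:spectral}
Suppose that~$A$ satisfies~$\CG_d$ on~$\CT$, and let~$\delta<1/d$. Then~$\|\Theta_{y,X}\|_\CT$ is negligible, uniformly for~$H(y)\ll X^\delta$.
\end{prop}

\begin{proof}
Write~$\max(1,\|y_v\|_v)=q_v^{k_v}$ for finite~$v$, and let~$\Fq$ be the ideal with exponents~$k_v$. Then~$H(y)=\Nm\Fq\cdot Y$, with~$Y$ as in Lemma~\ref{lem:capelli}.

Take~$\Pi$ with all~$\tau_i\in\CT$. Unfolding and Mellin inversion give, for~$\sigma$ large,
\begin{equation}\label{eqn:mellin}
\langle\Theta_{y,X},E\rangle=\frac1{2\pi i}\int_{(\sigma)}\widehat w(s)\,\bigl(X|\det a_r|^{-1}\bigr)^sZ(s,E)\,ds,
\end{equation}
where~$\widehat w$ is entire and rapidly decreasing in vertical strips, and
\begin{align*}
Z(s,E)&=\int_{\RU_r(\BA)\bs\RG_r(\BA)}W(g)\psi(e_rgy)W_E(g)|\det a_rg|^s\,dg\\
&=L(s,A\times\Pi)\,Z_\infty(s)\prod_{v<\infty}Q_v(q_v^{-s}).
\end{align*}
Here~$Q_v$ is the polynomial of Lemma~\ref{lem:local}, which is~$1$ for almost all~$v$. The archimedean integral~$Z_\infty$ is entire and bounded in vertical strips, since~$W_\infty$ has compact support modulo~$\RU_r(F_\infty)$. By~$\CG_d$, we may move the contour in~\eqref{eqn:mellin} to~$\re s=-T$.

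For each ideal~$\Fb$ dividing~$\Fq^n$, let~$f_{s,\Fb}(g)$ be~$W(g)\psi(e_rgy)|\det g_\infty|^s$ if the finite part of~$\det a_rg$ generates~$\Fb$, and~$0$ otherwise. Then~$\langle\CP f_{s,\Fb},E\rangle$ is the product of~$Z_\infty(s)$ and the local integrals~$Z_b$, with~$b$ the exponent of~$\Fb$ at each place. By Lemma~\ref{lem:local}, we have~$Z(s,E)=0$ unless~$\Ff(\Pi)$ divides~$\Fq$. In that case, on~$\re s=-T$,
\[
|Z(s,E)|\le|L(s,A\times\Pi)|\left(\frac{\Nm\Fq}{\Nm\Ff(\Pi)}\right)^{nT}\Nm\Fq^{O(1)}\sum_{\Fb\mid\Fq^n}|\langle\CP f_{s,\Fb},E\rangle| .
\]

Let~$J=\lceil dT+B\rceil$, and let~$\mu$ be the infinitesimal character of~$\Pi$. By~$\CG_d$,
\[
L(s,A\times\Pi)\ll_T(1+|s|)^{O_T(1)}\,\Nm\Ff(\Pi)^{dT+B}\,C_\infty(\mu)^J .
\]
For~$D\in\CD_J$ we have~$\langle\CP(Df),E\rangle=D(-\mu)\langle\CP f,E\rangle$, and~$C_\infty(-\mu)=C_\infty(\mu)$. Since~$d\ge n$, Lemma~\ref{lem:capelli}(1) gives
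\[
Z(s,E)\ll_T(1+|s|)^{O_T(1)}\,\Nm\Fq^{dT+O(1)}\sum_{\Fb\mid\Fq^n}\sum_{D\in\CD_J}|\langle\CP(Df_{s,\Fb}),E\rangle| .
\]

We insert this in~\eqref{eqn:mellin} and take the $L^2$-norm over~$\Pi$ and~$E$. By Minkowski's inequality and the spectral decomposition, each pairing on the right may be replaced by~$\|\CP(Df_{s,\Fb})\|_2$. By Lemmas~\ref{lem:capelli}(2) and~\ref{lem:trivial}, this norm is~$\ll_T(1+|s|)^{O_T(1)}Y^J\,\Nm\Fq^{O(1)}$. Hence
\[
\|\Theta_{y,X}\|_\CT\ll_TX^{-T}H(y)^{dT+O(1)}\ll_TX^{-(1-d\delta)T+O(1)},
\]
and~$T$ is arbitrary.
\end{proof}

\begin{cor}\label{cor:pointwise}
Suppose that~$A$ satisfies~$\CG_d$ on~$\CT$, and let~$\delta<1/d$. Suppose also that either
\begin{enumerate}
\item $\CT$ contains all~$\tau$ of rank at most~$r$; or
\item $r=n$, $\CT=\CT(v_0,M)$ and~$\|y_{v_0}\|_{v_0}\ge q_{v_0}^{M+n}$.
\end{enumerate}
Then~$\Theta(y,g)$ is negligible in terms of~$X=X(g)$, uniformly for~$H(y)\ll X^\delta$.
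\end{cor}

\begin{proof}
Take~$w(1)=1$ and put~$\Phi=\Theta_{y,X}$. In case~(2), the only generic~$\Pi$ left out of~$\|\Phi\|_\CT$ are cuspidal, with conductor exponent less than~$M$ at~$v_0$. They contribute nothing, by Lemma~\ref{lem:local}(3), because~$v_0\in S$. So in both cases~$\|\Phi\|_2=\|\Phi\|_\CT$ is negligible.

Suppose that~$\eta=|\Phi(g)|>0$. By Lemma~\ref{lem:trivial}, we may assume that~$\|g\|\ll X^{O(1)}$, and both~$\Phi$ and its first derivatives are~$\ll X^{O(1)}$. Also,~$\Phi$ is right invariant under the principal congruence subgroup of level~$\Fq$. Thus~$|\Phi|\ge\eta/2$ on~$g\mathcal N$, where~$\mathcal N$ is the product of this subgroup and a bounded ball of radius~$\gg\eta X^{-O(1)}$. The map~$g\mathcal N\to[\RG_r]$ has fibres of size~$\ll X^{O(1)}$. Hence a fixed positive power of~$\eta$ is~$\ll X^{O(1)}\|\Phi\|_2^2$, and so~$\eta$ is negligible.
\end{proof}

\section{Heights}\label{S:heights}

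In this section, we use the periodicity~\eqref{eqn:periodic} to extend the range of Corollary~\ref{cor:pointwise}.

Given~$y\in\BA^r$ and~$g\in\RG_r(\BA)$, we put~$X=X(g)$ and
\[
h=\begin{pmatrix}g^{-1}&y\\0&1\end{pmatrix}\in\RG_{r+1}(\BA),\qquad\text{so that }|\det h|=X.
\]
For non-zero~$x\in F^{r+1}$, we write~$\height(hx)=\prod_v\|(hx)_v\|_v$, and we let~$t(x)$ be the last coordinate of~$x$. If~$x=(\xi,t)$ with~$t\ne0$, then~$y'=y+g^{-1}\xi/t$ satisfies
\begin{equation}\label{eqn:move}
\Theta(y',g)=\Theta(y,g),\quad H(y')=\height(hx),\quad\max(1,\|y'_v\|_v)=\frac{\|(hx)_v\|_v}{|t|_v}.
\end{equation}

\begin{lem}\label{lem:height}
\begin{enumerate}
\item There is~$x\ne0$ with~$\height(hx)\ll X^{1/(r+1)}$.
\item Fix a finite place~$v_0$ and an integer~$k\ge1$. There is~$y'\in y+g^{-1}F^r$ with
\[
\|y'_{v_0}\|_{v_0}\ge q_{v_0}^k\quad\text{and}\quad H(y')\ll H(y)+\bigl(X/H(y)\bigr)^{1/r}.
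\]
\end{enumerate}
\end{lem}

\begin{proof}
By reduction theory~\cite[I.2.1]{MW95}, we can write
\[
h=\kappa\cdot\diag(p_1,\ldots,p_{r+1})\cdot\gamma,
\]
where~$\kappa$ lies in a fixed compact set,~$\gamma\in\RG_{r+1}(F)$, and~$p_1\le\cdots\le p_{r+1}$ are positive reals embedded diagonally in~$F_\infty$. Let~$\ell_i$ be the id\`ele norm of~$p_i$, and let~$x_i$ be the $i$th column of~$\gamma^{-1}$. Then~$\prod\ell_i\asymp X$ and~$\height(hx_i)\asymp\ell_i$, which proves~(1). By the product formula,~$\height(hx)\gg\ell_j$ whenever~$x$ is not in the span of~$x_1,\ldots,x_{j-1}$.

For~(2), let~$j\ge2$ be least such that~$t(x_1)$ and~$t(x_j)$ are not both zero. The vector~$x_0=(0,1)$ has~$\height(hx_0)=H(y)$. If it is not in the span of~$x_1,\ldots,x_{j-1}$, then~$\ell_j\ll H(y)$. If it is, then~$t$ does not vanish on this span, so~$j=2$ and~$x_0$ is proportional to~$x_1$. In that case~$\ell_1\asymp H(y)$ and~$\ell_2^r\ll X/H(y)$. Either way,
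\[
\ell_j\ll H(y)+(X/H(y))^{1/r}.
\]

Fix a large integer~$K$, and a finite set of integers of~$F$ containing two representatives of each class of~$\Fo_{v_0}/\varpi_{v_0}^K\Fo_{v_0}$. Of the vectors~$x_1,x_j$, let~$x'$ be one for which~$|t(x')|_{v_0}$ is largest, and let~$x''$ be the other. We can choose~$m$ in our finite set so that~$x=mx'+x''$ satisfies
\[
0<|t(x)|_{v_0}\le q_{v_0}^{-K}|t(x')|_{v_0}.
\]
Then~$\height(hx)\ll_K\ell_j$. As the~$p_i$ are trivial at~$v_0$, we have~$\|(hx)_{v_0}\|_{v_0}\gg1$ and~$|t(x')|_{v_0}\le\|(hx')_{v_0}\|_{v_0}\ll1$, with constants independent of~$K$. For~$K$ large enough in terms of~$k$, the result follows from~\eqref{eqn:move}.
\end{proof}

From now until the end of Section~\ref{S:converse}, we take~$r=n$ and assume condition~(2) of Theorem~\ref{thm:main}. As~$n\le d<n+\frac12$, we can fix~$\delta$ with
\[
\frac2{2n+1}<\delta<\frac1d .
\]
We put~$\eps=1-n\delta$. Then~$0<2\eps<\delta$,~$n\eps<\frac12$ and~$\delta>\frac1{n+1}$.

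\begin{prop}\label{prop:denominator}
Suppose that~$y_v\notin\Fo_v^n$ for some finite place~$v\notin S$. Then~$\Theta(y,g)$ is negligible in terms of~$X=X(g)$, uniformly in~$v$ and for~$H(y)\ll X^\delta$.
\end{prop}

\begin{proof}
Write~$H=H(y)$. Suppose first that~$H\ge X^\eps$. Then~$(X/H)^{1/n}\le X^\delta$. By Lemma~\ref{lem:height}(2), we can move~$y$ to a point of height~$\ll X^\delta$ to which Corollary~\ref{cor:pointwise}(2) applies.

Now suppose that~$H<X^\eps$, and put~$q=q_v$, so that~$q\le H<X^\eps$. Since~$n\eps<1$, there is a least~$i\ge1$ with~$q^iH\ge(q^{ni}X)^\eps$. By minimality,~$q^{(i-1)/2}\le X^\eps$, so that~$q^i\le X^{3\eps}$. Also by minimality,
\[
q^iH<q\,(q^{ni}X)^\eps\le(q^{ni}X)^{2\eps}\le(q^{ni}X)^\delta .
\]
We apply~\eqref{eqn:dilate} with this~$i$. Because~$y_v$ is not integral, \emph{every} point~$y^{(b)}$ has height exactly~$q^iH$, while~$X(gz_v^i)=q^{ni}X$. So each of the~$q^{ni}$ terms is negligible, by the first case. Finally,~$|\omega_v|^{-i}\le q^{n\theta i}\le X^{O(1)}$.
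\end{proof}

\section{The converse theorem}\label{S:converse}

We can now construct the cusp form. Let~$\mathcal Y$ be the set of~$y\in\BA^n$ with~$y_v=0$ for all finite~$v\notin S$. Recall the place~$v_1$ and the central element~$z$ fixed in Section~\ref{S:poincare}, and put~$\Omega=\omega_{v_1}q_1^n$.

\begin{prop}\label{prop:limit}
For~$y\in\mathcal Y$, the limit
\[
\phi_y(g)=\lim_{i\to\infty}\Omega^{-i}\,\Theta(y,gz^i)
\]
exists. It is a continuous function on~$[\RG_n]$, bounded wherever~$|\det g|^{\pm1}$ is bounded, and right invariant under~$\RG_n(\Fo_v)$ for all finite~$v\notin S$. Moreover:
\begin{enumerate}
\item $T_{v,j}\phi_y=q_v^j\chi_j(A_v)\phi_y$, for all finite~$v\notin S$ and~$1\le j\le n$;
\item $\phi_y\cdot w(|\det|)$ lies in the cuspidal subspace of~$L^2([\RG_n])$, for all~$w\in C_c^\infty(\BR_{>0})$;
\item $\phi_y\ne0$ for some~$y\in\mathcal Y$.
\end{enumerate}
\end{prop}

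\begin{proof}
Apply~\eqref{eqn:dilate} at~$v_1$, with~$i=1$. The terms with~$b\notin\Fo_{v_1}^n$ are covered by Proposition~\ref{prop:denominator}. So, if~$X=X(g)\ge1$ and~$H(y)\ll X^\delta$, then
\[
\Theta(y,g)=\Omega^{-1}\Theta(y,gz)+O_T(X^{-T}).
\]
We apply this to~$gz^i$, for which~$X(gz^i)=q_1^{ni}X$. For~$T$ large, the errors~$|\Omega|^{-i}(q_1^{ni}X)^{-T}$ are summable. Hence the limit exists, uniformly wherever~$|\det g|^{\pm1}$ is bounded, and it inherits continuity, boundedness and invariance from~$\Theta$. We also obtain
\begin{equation}\label{eqn:approx}
\Theta(y,g)=\phi_y(g)+O_T(X^{-T}),\qquad\text{uniformly for }y\in\mathcal Y\text{ with }H(y)\ll X^\delta .
\end{equation}

For~(1), replace~$g$ by~$gz^i$ in~\eqref{eqn:hecke}, multiply by~$\Omega^{-i}$, and let~$i\to\infty$. The terms with~$b\notin\Fo_v^n$ tend to zero, by Proposition~\ref{prop:denominator}. The remaining terms tend to~$T_{v,j}\phi_y(g)$.

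For~(2), put~$X_i=q_1^{ni}$. The function~$\phi_y\cdot w(|\det|)$ is the limit in~$L^2$ of the functions~$g\mapsto\Omega^{-i}\Theta_{y,X_i}(gz^i)$. Translation by~$z$ is unitary and preserves the cuspidal subspace. Since~$\CT=\CT(v_0,M)$ contains all~$\tau$ of rank less than~$n$, the non-cuspidal part of~$\Theta_{y,X_i}$ has norm at most~$\|\Theta_{y,X_i}\|_\CT$. This is negligible, by Proposition~\ref{prop:spectral}, so the limit is cuspidal.

For~(3), suppose that every~$\phi_y$ is zero. Let~$g=g_0z^i$, as in Lemma~\ref{lem:lower}, with~$i$ large, and let~$y\in\BA^n$ be arbitrary. For non-zero~$\xi\in F^n$ we have
\begin{equation}\label{eqn:horizontal}
\height(g^{-1}\xi)=q_1^i\height(g_0^{-1}\xi)\gg X^{1/n}.
\end{equation}
So the vector~$x$ of Lemma~\ref{lem:height}(1) has~$t(x)\ne0$. By~\eqref{eqn:move}, we have~$\Theta(y,g)=\Theta(y',g)$ for some~$y'$ with~$H(y')\ll X^{1/(n+1)}\le X^\delta$. If~$y'$ is not integral at some finite place outside~$S$, this value is negligible by Proposition~\ref{prop:denominator}. Otherwise we may take~$y'\in\mathcal Y$, and it is negligible by~\eqref{eqn:approx}. This contradicts Lemma~\ref{lem:lower}.
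\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume~(2). Choose~$y$ with~$\phi_y\ne0$ and put~$\phi=|\det|\cdot\phi_y$. By Proposition~\ref{prop:limit}(1), we have~$T_{v,j}\phi=\chi_j(A_v)\phi$.

For~$t>0$, let~$a(t)$ be the positive real scalar matrix in~$\RG_n(F_\infty)$ with~$|\det a(t)|=t$. Let~$[\RG_n]^1$ be the subset of~$[\RG_n]$ where~$|\det|=1$. By Proposition~\ref{prop:limit}(2), there are a unitary cuspidal representation~$\pi_0$, trivial on the~$a(t)$, and a form~$\varphi\in\pi_0$ which is spherical at all finite~$v\notin S$, such that the continuous function
\[
I(t)=\int_{[\RG_n]^1}\phi(a(t)g)\,\overline{\varphi(g)}\,dg
\]
is not identically zero. The operator~$T_{v,j}$ multiplies~$|\det g|$ by~$q_v^{-j}$, so
\begin{equation}\label{eqn:I}
\chi_j(A_v)\,I(t)=\chi_j(A(\pi_{0,v}))\,I(tq_v^{-j}).
\end{equation}

Taking~$v=v_1$ and~$j=n$, we see that~$I(t)$ is a power of~$t$ times a periodic function of~$\log t$. Some Fourier coefficient of the latter is non-zero. So there is~$\nu\in\BC$ such that~$t^{-\nu}I(t)$ is periodic in~$\log t$ with non-zero mean. Multiplying~\eqref{eqn:I} by~$t^{-\nu}$ and taking means, we get
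\[
\chi_j(A_v)=q_v^{-j\nu}\chi_j(A(\pi_{0,v}))
\]
for all~$j$ and all finite~$v\notin S$. Thus~$\pi=\pi_0\otimes|\det|^\nu$ satisfies~(1).

The converse is standard. Assume~(1), and take~$M$ larger than the conductor exponent of~$\pi$ at~$v_0$. Then no~$\tau\in\CT(v_0,M)$ is a twist of~$\widetilde\pi$ by a power of~$|\det|$. So the complete $L$-function of~$\pi\times\tau$ is entire, is bounded in vertical strips, and satisfies a functional equation~\cite{JPSS83,MW89,GS01}. Its analytic conductor is~$\ll C(\tau)^n$, by~\cite{BH97} at the finite places. The Phragm\'en--Lindel\"of principle now gives~$\CG_n$, since removing the Euler factors at~$S$ costs only~$O_T(1)$ in~$\re s\ge-T$.
\end{proof}

\section{Arbitrary polynomial growth}\label{S:growth}

When~$d$ is large, the points of height at most~$X^{1/d}$ are too sparse for the argument above. In this section, we compensate by raising the rank.

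\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Put~$m=[d]$, and suppose that~$A$ satisfies~$\CG_d$ on the set of all~$\tau$ of rank at most~$m$. For~$n\le r\le m$, we write~$W_r$,~$\Theta_r$ and~$V_r$ for the functions of Section~\ref{S:poincare}. We choose the archimedean function on~$\RG_m$ to be non-zero at the identity, and define the others by
\[
W_{r+1,\infty}(\diag(g,1))=|\det g|^{1/2}W_{r,\infty}(g).
\]
The local functions at the finite places satisfy the same relation, by their definition. Since~$a_{r+1}\Fd^{-1}=\diag(a_r,1)$, it follows that, for~$r<m$,
\begin{equation}\label{eqn:up}
V_{r+1}(g')=|\det a_rg|^{1/2}\,\Theta_r(y,g),\qquad\text{where }g'=\Fd^{-1}\begin{pmatrix}g&gy\\0&1\end{pmatrix}.
\end{equation}

Fix exponents~$1/d>\delta_n>\cdots>\delta_m>1/(m+1)$. We claim that~$\Theta_r(y,g)$ is negligible in terms of~$X=X(g)$, uniformly in~$y$, provided that
\begin{equation}\label{eqn:noshort}
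\height(g^{-1}\xi)\ge X^{\delta_r}\quad\text{for all non-zero }\xi\in F^r.
\end{equation}
We argue by descending induction on~$r$, and we may assume that~$X$ is large. Let~$h$ be as in Section~\ref{S:heights}.

Suppose first that~$\height(hx)<X^{\delta_r}$ for some~$x\ne0$. Then~$t(x)\ne0$, by~\eqref{eqn:noshort}, and the claim follows from~\eqref{eqn:move} and Corollary~\ref{cor:pointwise}(1). By Lemma~\ref{lem:height}(1), this case always occurs when~$r=m$.

Otherwise~$r<m$. We have~$X(g')\asymp X$ and
\[
\height\bigl(g'^{-1}(\xi,t)\bigr)=|\Fd|\height\bigl(h(\xi,-t)\bigr)\gg X^{\delta_r}
\]
for all non-zero~$(\xi,t)$. So~$g'$ satisfies~\eqref{eqn:noshort} in rank~$r+1$, and~$\sup_{y'}|\Theta_{r+1}(y',g')|$ is negligible by induction. The claim now follows from~\eqref{eqn:V} and~\eqref{eqn:up}.

As~$\delta_n<1/n$, the elements~$g_0z^i$ satisfy~\eqref{eqn:noshort} for large~$i$, by~\eqref{eqn:horizontal}. So the claim for~$r=n$ contradicts Lemma~\ref{lem:lower}.
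\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
By Theorem~\ref{thm:growth}, some~$L(s,A\times\tau)$ has a pole. After twisting~$\tau$ by~$|\det|^{it}$, we may assume that it is at~$s=1$. We discard the finitely many places where~$\tau$ is ramified, whose Euler factors are holomorphic and non-zero there, and put~$b_{v,l}=\sum_j\beta_{v,j}^l$. By~\cite{JS81}, the series~$\sum_{v,l}|b_{v,l}|^2/(lq_v^{l\sigma})$ converges for~$\sigma>1$ and is~$\log\frac1{\sigma-1}+O(1)$ as~$\sigma\to1^+$.

By the Cauchy--Schwarz inequality,~$\sum_v\sum_{l\ge2}|b_{v,l}|/(lq_v^l)$ converges. Taking the logarithm of the Euler product therefore gives
\[
\re\sum_v\tr(A_v)\,b_{v,1}\,q_v^{-\sigma}\ge\log\frac1{\sigma-1}-O(1).
\]
Expanding the square, we find that~$\sum_v|\tr A_v-\overline{b_{v,1}}|^2q_v^{-\sigma}$ stays bounded as~$\sigma\to1^+$. The corollary follows, with~$\pi=\widetilde\tau$.
\end{proof}

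\begin{thebibliography}{CKPSS04}

\bibitem[ALSX16]{ALSX16}
M. Adrian, B. Liu, S. Stevens and P. Xu,
{\it On the Jacquet conjecture on the local converse problem for $p$-adic $\GL_N$.}
Represent. Theory \textbf{20} (2016), 1--13.

\bibitem[AK26]{AK26}
S. Agarwal and M. Krishnamurthy,
{\it A converse theorem for $\GL(2)$ over global fields without root numbers.}
arXiv:2611.02217.

\bibitem[Be84]{Be84}
J. Bernstein,
{\it $P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case).}
Lecture Notes in Math. \textbf{1041}, Springer, 1984, 50--102.

\bibitem[BBB+18]{BBB18}
S. Bettin, J. Bober, A. Booker, B. Conrey, M. Lee, G. Molteni, T. Oliver, D. Platt and R. Steiner,
{\it A conjectural extension of Hecke's converse theorem.}
Ramanujan J. \textbf{47} (2018), 659--684.

\bibitem[BL24]{BL24}
V. Blomer and W. H. Leung,
{\it A $\GL(3)$ converse theorem via a ``beyond endoscopy'' approach.}
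arXiv:2401.04037.

\bibitem[B03]{B03}
A. Booker,
{\it Poles of Artin $L$-functions and the strong Artin conjecture.}
Ann. of Math. (2) \textbf{158} (2003), 1089--1098.

\bibitem[B19]{B19}
A. Booker,
{\it A converse theorem without root numbers.}
Mathematika \textbf{65} (2019), 862--873.

\bibitem[BK11]{BK11}
A. Booker and M. Krishnamurthy,
{\it A strengthening of the $\GL(2)$ converse theorem.}
Compos. Math. \textbf{147} (2011), 669--715.

\bibitem[BLZ26]{BLZ26}
A. Booker, M. Lee and N. Zubrilina,
{\it Towards a twistless converse theorem.}
arXiv:2611.07921.

\bibitem[BH97]{BH97}
C. Bushnell and G. Henniart,
{\it An upper bound on conductors for pairs.}
J. Number Theory \textbf{65} (1997), 183--196.

\bibitem[C19]{C19}
J. Chai,
{\it Bessel functions and local converse conjecture of Jacquet.}
J. Eur. Math. Soc. \textbf{21} (2019), 1703--1728.

\bibitem[CKPSS04]{CKPSS04}
J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi,
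{\it Functoriality for the classical groups.}
Publ. Math. IH\'ES \textbf{99} (2004), 163--233.

\bibitem[CPS94]{CPS94}
J. Cogdell and I. Piatetski-Shapiro,
{\it Converse theorems for $\GL_n$.}
Publ. Math. IH\'ES \textbf{79} (1994), 157--214.

\bibitem[CPS99]{CPS99}
J. Cogdell and I. Piatetski-Shapiro,
{\it Converse theorems for $\GL_n$. II.}
J. Reine Angew. Math. \textbf{507} (1999), 165--188.

\bibitem[GS01]{GS01}
S. Gelbart and F. Shahidi,
{\it Boundedness of automorphic $L$-functions in vertical strips.}
J. Amer. Math. Soc. \textbf{14} (2001), 79--107.

\bibitem[HU91]{HU91}
R. Howe and T. Umeda,
{\it The Capelli identity, the double commutant theorem, and multiplicity-free actions.}
Math. Ann. \textbf{290} (1991), 565--619.

\bibitem[JL70]{JL70}
H. Jacquet and R. Langlands,
{\it Automorphic forms on $\GL(2)$.}
Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem[JL18]{JL18}
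H. Jacquet and B. Liu,
{\it On the local converse theorem for $p$-adic $\GL_n$.}
Amer. J. Math. \textbf{140} (2018), 1399--1422.

\bibitem[JPSS79]{JPSS79}
H. Jacquet, I. Piatetski-Shapiro and J. Shalika,
{\it Automorphic forms on $\GL(3)$. I, II.}
Ann. of Math. (2) \textbf{109} (1979), 169--258.

\bibitem[JPSS83]{JPSS83}
H. Jacquet, I. Piatetski-Shapiro and J. Shalika,
{\it Rankin--Selberg convolutions.}
Amer. J. Math. \textbf{105} (1983), 367--464.

\bibitem[JS81]{JS81}
H. Jacquet and J. Shalika,
{\it On Euler products and the classification of automorphic representations. I, II.}
Amer. J. Math. \textbf{103} (1981), 499--558 and 777--815.

\bibitem[JN19]{JN19}
S. Jana and P. Nelson,
{\it Analytic newvectors for $\GL_n(\BR)$.}
arXiv:1911.01880.

\bibitem[MW89]{MW89}
C. M\oe glin and J.-L. Waldspurger,
{\it Le spectre r\'esiduel de $\GL(n)$.}
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

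\bibitem[MW95]{MW95}
C. M\oe glin and J.-L. Waldspurger,
{\it Spectral decomposition and Eisenstein series.}
Cambridge Tracts in Math. \textbf{113}, Cambridge University Press, 1995.

\bibitem[S76]{S76}
T. Shintani,
{\it On an explicit formula for class-$1$ ``Whittaker functions'' on $\GL_n$ over $P$-adic fields.}
Proc. Japan Acad. \textbf{52} (1976), 180--182.

\bibitem[V02]{V02}
A. Venkatesh,
{\it Limiting forms of the trace formula.}
Thesis, Princeton University, 2002.

\bibitem[W67]{W67}
A. Weil,
{\it \"Uber die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen.}
Math. Ann. \textbf{168} (1967), 149--156.

\end{thebibliography}
\end{document}
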